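# Relevance implies period: the non-tempered Gan–Gross–Prasad conjecture over ℝ and ℂ

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a relevant pair of Arthur parameters has exactly one distinguished member in its L-packet, namely the one selected by root numbers. This holds for all Bessel and Fourier–Jacobi models of archimedean classical groups. We also determine the branching law between all cohomological unitary representations of $U(p,q)$ and $U(p-1,q)$. This gives the converse direction of the conjecture for those representations, and the total multiplicity of their Arthur packets.

## 1. Introduction

### 1.1 The problem

Let $F=\mathbb R$ or $\mathbb C$, and let $E=F$ or $E/F=\mathbb C/\mathbb R$. We consider the pairs of groups attached in [GGP1] to spaces $W\subset V$ over $E$:

- **Bessel:** two special orthogonal or two unitary groups, with $\dim V/W$ odd.
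- **Fourier–Jacobi:** two unitary groups, or a symplectic and a metaplectic group, with $\dim V/W$ even.

Representations are Casselman–Wallach. For representations $X,Y$ of the two groups, in either order, $m(X,Y)$ is the dimension of the space of Bessel or Fourier–Jacobi functionals. We call these functionals *periods*.

The ordered pair $(X,Y)$ is *basic* if $\dim V/W\le1$ and $X$ lives on $V$. Periods are then invariant forms on $X\otimes Y$ (Bessel) or on $X\otimes Y\otimes\bar\omega$ (Fourier–Jacobi), where $\omega$ is the Weil representation.

We identify irreducible bounded representations $\rho$ of the Weil group $W_E$ with unitary discrete series of $GL_k(E)$. Thus $k=1$, or $k=2$ and $E=\mathbb R$. Let $\mu$ be the splitting character of $\omega$ in the unitary Fourier–Jacobi case, and $\mu=1$ otherwise. With $c$ the Galois conjugation of $E/F$, put
$$\rho_s=\rho|\det|_E^s,\qquad \rho^*=(\rho^c)^\vee,\qquad \rho^\circ=\rho^c\otimes\mu .$$

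An Arthur parameter $\psi$ is a sum of blocks $\rho\boxtimes S_d$. Its L-parameter $\phi_\psi$ replaces each block by $\rho_{(d-1)/2}+\rho_{(d-3)/2}+\dots+\rho_{(1-d)/2}$. A pair $(\psi,\psi')$ is *relevant* if there is a partial matching between their blocks that covers all blocks with $d\ge2$ and matches $\rho\boxtimes S_d$ only with $\rho^\circ\boxtimes S_{d\pm1}$.

Gan, Gross and Prasad [GGP2, Conjectures 6.1 and 7.1] predict the following over every local field.

**(I)** If $(\psi,\psi')$ is relevant, exactly one pair in the Vogan L-packet of $(\phi_\psi,\phi_{\psi'})$ has a period, and it is given by the root-number character of [GGP1].

**(II)** If two representations of Arthur type have a period, they lie in the Arthur packets of some relevant pair.

They also ask for the distinguished members and the total multiplicity of a whole Arthur packet.

### 1.2 Previous results

For general linear groups the conjecture is known. The non-archimedean case is due to Gurevich and Chan. The archimedean case is due to C. Chen–R. Chen and Boisseau.

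For non-archimedean Bessel models, R. Chen, Chong and Wang [CCW] recently proved (I), and (II) for co-tempered parameters. For some inner forms they assume expected properties of Arthur packets.

For archimedean classical groups, the generic case is known [He, BP, X1, X2, Lu, CL, C, CCZ]. Beyond it, the results I know concern special families. These include rank-one orthogonal groups [KS1], families obtained by translation [KS2], and stable-range theta lifts [CCZ].

### 1.3 New results

Write $\pi_0$ for the tempered representation in the Langlands data of $\pi$.

**Theorem A.** *Statement (I) holds for every Bessel and Fourier–Jacobi pair over $\mathbb R$ and $\mathbb C$, in every codimension. More precisely, if $(\psi,\psi')$ is relevant, then $m(\pi,\sigma)=m(\pi_0,\sigma_0)$ for every $(\pi,\sigma)$ in the L-packet of $(\phi_\psi,\phi_{\psi'})$, on every relevant pure inner form.*

Call an irreducible unitary representation of $U(p,q)$ *cohomological* if it has the infinitesimal character $\Lambda$ of a finite-dimensional representation. We view $\Lambda$ as a set of $p+q$ real numbers. These representations are the $A_{\mathfrak q}(\lambda)$ in the good range [VZ, Sa]. Each is given by a partition of $\Lambda$ into *blocks* of consecutive numbers, with a signature $(p_i,q_i)$ on each block.

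Its *diagram* is drawn as follows. In each block, join the outermost $\min(p_i,q_i)$ pairs of points by nested arcs. Give the remaining points, the *core* of the block, the sign of $p_i-q_i$.

**Theorem B.** *Let $\pi$ and $\sigma$ be cohomological representations of $U(p,q)$ and $H=U(p-1,q)$. Then $\operatorname{Hom}_H(\pi,\sigma)\ne0$ if and only if both of the following hold.*

**(B1)** *List the signed points of both diagrams in decreasing order. The $j$-th has sign $(-1)^{j-1}$ if it belongs to $\pi$, and sign $(-1)^j$ if it belongs to $\sigma$.*

**(B2)** *For every arc $\{x<y\}$ of either diagram, the other diagram has either the arc $\{x+\frac12,y-\frac12\}$, or the points $x+\frac12,\dots,y-\frac12$ all carrying the same sign.*

Without arcs, this is He's interlacing law for discrete series [He].

**Corollary C.** *Statement (II) holds for cohomological representations of $U(p,q)\supset U(p-1,q)$. If $(\psi,\psi')$ is a relevant pair of cohomological Arthur parameters, the total multiplicity of its Arthur packet, over all $(p,q)$ with $p+q$ fixed, is*
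$$\prod\max(d,d'),$$
*where the product runs over matched pairs of blocks, of lengths $d$ and $d'$.*

I do not prove (II) beyond this case.

### 1.4 Method

Our proof is an induction by reciprocity: delete two entries from the parameter of the larger group, and exchange the roles of the two groups. A similar induction in [He] deletes two entries of opposite sign from a Harish-Chandra parameter and restores them by an invariant tensor product.

We delete instead the two ends of a longest Arthur block. They are restored by parabolic induction, for which reciprocity comes from the orbit analysis of Mœglin–Waldspurger [MW] and Chen [C]. This produces a period on an induced module. The main work is to show that it descends to the Langlands quotient.

As in [CCW], blocks of length two are the hard case. There they are treated by decomposing $p$-adic induced representations. We use a first-order deformation (Proposition 4.3) that works uniformly for all the groups.

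## 2. Results used

The symbols $\times$ and $\rtimes$ denote normalized parabolic induction. Let $r_k(X)$ be the normalized Jacquet module $H_0(\mathfrak u,X)$ of the underlying Harish-Chandra module, for the stabilizer of an isotropic $k$-plane. An *exponent* of $r_k(X)$ is a number $x$ such that $|\det|^x$ is the absolute value of a generalized eigencharacter of the central subgroup $\mathbb R_{>0}\subset GL_k(E)$.

For metaplectic groups, $\rtimes$ and $r_k$ include the usual genuine character of $GL_k$, which cancels against the one in $\bar\omega$. For even special orthogonal groups we suppress conjugation by the full orthogonal group. This does not affect $m$, since that conjugation is inner on the odd orthogonal partner.

We use these standard facts of real representation theory [K, V, SV].

**(L1)** An irreducible $\pi$ is the unique irreducible quotient of its standard module
$$I_\pi=\rho^1_{s_1}\times\dots\times\rho^r_{s_r}\rtimes\pi_0,\qquad s_1\ge\dots\ge s_r>0,$$
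and occurs there once. It is also the unique irreducible submodule of $\rho^{1*}_{-s_1}\times\dots\times\rho^{r*}_{-s_r}\rtimes\pi_0$. We call the $s_i$ the exponents of $\pi$. Put $e(\pi)=s_1$, or $0$ if $r=0$. All composition factors of $I_\pi$ have $e\le e(\pi)$, and all exponents of $r_k(I_\pi)$ are $\ge-e(\pi)$.

**(L2)** If $|x-y|<1$, then $\rho_x\times\rho'_y$ is irreducible and isomorphic to $\rho'_y\times\rho_x$. Standard modules with $s_1<\frac12$ are irreducible. The unique irreducible submodule $u(\rho)$ of $\rho_{-1/2}\times\rho_{1/2}$ is unitary: it is a character or a Speh representation.

**(L3)** Let $\pi_0$ be tempered with parameter $\phi_0$.

- The summands of $\rho\rtimes\pi_0$ are distinct members of one L-packet.
- If $\rho+\rho^*\subset\phi_0$, then $\pi_0$ is a summand of $\rho\rtimes\pi_0''$, with $\pi_0''$ tempered of parameter $\phi_0-\rho-\rho^*$.
- If $\rho\cong\rho^*$ occurs in $\phi_0$, then $\rho\boxtimes\pi_0$ is fixed by the nontrivial Weyl element, and $\rho\rtimes\pi_0$ is irreducible.
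- Inducing $\pi_0$ with conjugate-self-dual $\rho$'s of sign opposite to that of $\phi_0$ gives an irreducible representation.

We also use the following results on periods.

**(M1)** For irreducible $X,Y$, we have $m(X,Y)\le1$ [SZ, JSZ, LS]. In a tempered Vogan L-packet exactly one relevant pair has $m=1$, and it is given by the root-number character [He, BP, X1, X2, Lu, CL, C, CCZ].

**(M2)** $m(I_\pi,I_\sigma)=m(\pi_0,\sigma_0)$ [C, first main theorem].

**(M3)** Let $X,Y$ be irreducible and let $\tau$ be a generic representation of $GL_k(E)$. Suppose that $(\tau\rtimes X,Y)$ is basic, or that $k=1$ and $(X,Y)$ is a basic Fourier–Jacobi pair. Then
$$m(X,Y)\le m(\tau\rtimes X,Y).$$
Equality holds for $\tau=|\cdot|^{z_1}\times\dots\times|\cdot|^{z_k}$ when $(z_j)$ avoids countably many algebraic hypersurfaces [C, second main theorem].

A *padding* of an irreducible pair $(X,Y)$ is a pair $(\xi\rtimes X,\xi'\rtimes Y)$, where $\xi,\xi'$ are products of characters $|\cdot|^{it_j}$ with $t_j$ real. We always take $(t_j)$ outside countably many hyperplanes, so that these inductions preserve irreducibility and commute with all other factors in use. Padding changes only the tempered part of the Langlands data.

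**Lemma 2.1.** *Every padding has multiplicity at least $m(X,Y)$. For prescribed numbers of characters, some padding has multiplicity exactly $m(X,Y)$. One choice works for finitely many pairs on the same groups.*

*Proof.* Call the addition of characters as in (M3) a move. One move makes any pair basic. Two further moves add one character to each side. So a pair $P_0$ and a padding $P_1$ lead by moves to a common padding $P_2$, and $m(P_0),m(P_1)\le m(P_2)$.

Choosing the characters successively in general position along the moves from $P_1$ gives $m(P_2)=m(P_1)$. This proves the first claim. Choosing them along the moves from $P_0$ gives $m(P_1)\le m(P_2)=m(P_0)$, which proves the others. ∎

Thus we may prescribe the codimension and which group is larger. We always pad enough that the tempered parts have Witt index at least three. This avoids low-dimensional exceptions in the orbit descriptions below.

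## 3. Reciprocity and its boundary term

For a basic pair $(\tau\rtimes X,Y)$, let $H$ be the group of $Y$, with Levi subgroup $GL_k(E)\times H_1$. Put $X^\flat=X|_{H_1}$ in the Bessel case. In the Fourier–Jacobi case put $X^\flat=X\otimes\bar\omega_1$, where $\omega_1$ is the Weil representation for $H_1$.

**Lemma 3.1.** *Let $X,Y$ be irreducible, and suppose that all composition factors of $\tau$ equal $\rho_s$. Assume that $(\tau\rtimes X,Y)$ is basic, $m(X,Y)=0$, and $e(Y)\le s+\frac12$. Then the periods of $(\tau\rtimes X,Y)$ inject, naturally in $\tau$, into the invariant pairings between*
$$\tau\mu^{-1}|\det|^{1/2}\boxtimes X^\flat\quad\text{and}\quad r_k(Y).$$
*In particular they vanish if $e(Y)<s+\frac12$.*

*Proof.* Periods are $H$-invariant pairings of $Y$ with $(\tau\rtimes X)|_H$ or with $(\tau\rtimes X)\otimes\bar\omega$. Each of these is a space of Schwartz sections over a space with two $H$-orbits.

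- In the Bessel case, the points are isotropic $k$-planes $L\subset V$. The closed orbit is $L\subset W$. On the open orbit put $L_1=L\cap W$.
- In the Fourier–Jacobi case, use the mixed model of $\omega$. The points are pairs $(L,z)$ with $z\in L^*$. The closed orbit is $z=0$. On the open orbit put $L_1=\ker z$.

In both cases the conormal space of the closed orbit is $L$. Taylor expansion along that orbit has graded pieces
$$\big(\tau\mu^{-1}|\det|^{1/2}\otimes \operatorname{Sym}^j(L\otimes_{\mathbb R}\mathbb C)\big)\rtimes X^\flat,\qquad j\ge0. \tag{1}$$
The factor $|\det|^{1/2}$ comes from the two modulus characters in the Bessel case, and from $\omega$ otherwise.

Now consider the open orbit. If $k=1$, its stabilizer is the group of $X$, or the corresponding Jacobi group. By Frobenius reciprocity for Schwartz induction [CS], each composition factor of $\tau$ contributes the periods of $(X,Y)$. These vanish.

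If $k=2$, the stabilizer acts on $\tau$ through the mirabolic subgroup. The Kirillov model of $\rho$ consists of the functions equal to $|a|^{\kappa+1/2}f_\pm(a)$ on $\pm a>0$, with $f_\pm\in\mathcal S(\mathbb R)$ and $\kappa>0$ fixed. Its subspace $\mathcal S(\mathbb R^\times)$ is Schwartz-induced from the Whittaker character. This subspace again contributes the periods of $(X,Y)$, now in codimension three or four, and they vanish.

Taylor expansion at $a=0$ filters the quotient by characters. The unipotent radical of the stabilizer of $L_1$ acts trivially on the resulting fibres. So the remaining pieces have the form
$$\eta\rtimes(\,\cdot\,),\qquad \eta\text{ a character of }\mathbb R^\times,\quad |\eta|=|\cdot|^{s+\kappa+1/2+j},\quad j\ge0. \tag{2}$$

A continuous form on a space of Taylor series has finite order. It therefore suffices to examine the graded pieces. By Frobenius reciprocity and (L1), a parabolically induced piece whose $GL$-exponent exceeds $e(Y)$ has no invariant pairing with $Y$. This excludes (2), and (1) for $j>0$. Frobenius reciprocity for $j=0$ gives the assertion. ∎

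**Corollary 3.2.** *Let $\pi,\pi',\sigma$ be irreducible, with $\pi$ a quotient of $\rho_s\rtimes\pi'$ and $e(\sigma)<s+\frac12$. If $m(\pi,\sigma)\ne0$, then $m(\pi',\sigma)\ne0$.*

*Proof.* Pad so that $(\pi,\sigma)$ becomes basic and $m(\pi',\sigma)$ is unchanged. Then apply Lemma 3.1. ∎

The boundary term also constructs periods. Put $\tau^\dagger=\tau^\vee\mu|\det|^{-1/2}$, so that
$$(\rho^*_{-s})^\dagger=\rho^\circ_{s-1/2},\qquad(\rho^\circ)^\dagger=\rho^*_{-1/2}.$$
Call a submodule of an induced representation *full* if evaluation at $1$ maps it onto the inducing representation. If the inducing representation is irreducible, every nonzero submodule is full.

**Lemma 3.3.** *Let $(X,Y)$ be basic with $m(X,Y)\neq0$, and let $\tau$ be irreducible. Then:*

- *$m(A,\tau^\dagger\rtimes Y)\ne0$ for every full $A\subset\tau\rtimes X$;*
- *$m(\tau\rtimes X,A)\ne0$ for every full $A\subset\tau^\dagger\rtimes Y$.*

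*Proof.* Let $b$ be the product of a nonzero period of $(X,Y)$ with the canonical pairing on $\tau\otimes\tau^\vee$. Let $P\subset H$ be the stabilizer of an isotropic $k$-plane. By (1) with $j=0$,
$$(f,f')\longmapsto\int_{P\backslash H}b(f(h),f'(h))\,dh$$
is a period. In the Fourier–Jacobi case, $b$ has the further argument $(\bar\omega(h)\varphi)(0)$.

By fullness we can choose the section in $A$ so that the integrand can be made nonzero at $h=1$. The other section may be prescribed arbitrarily over $P\backslash H$. Taking it to be a sufficiently concentrated bump section makes the integral nonzero. ∎

**Lemma 3.4.** *If $m(I_\pi,\sigma)\ne0$ and $m(\pi,I_\sigma)\ne0$, then $m(\pi,\sigma)=1$.*

*Proof.* By (M1) and (M2), the two periods pull back to proportional periods of $(I_\pi,I_\sigma)$. This common period kills the kernels of both Langlands quotient maps. ∎

**Proposition 3.5.** *Let $s=e(\pi)\ge e(\sigma)$ with $s\ge1$. Suppose that $\rho_s$ and $\rho^\circ_{s-1/2}$ occur in the Langlands data of $\pi$ and $\sigma$ respectively. Let $\pi',\sigma'$ be obtained by deleting them. If $m(\pi',\sigma)=m(\pi',\sigma')=1$, then $m(\pi,\sigma)=1$.*

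*Proof.* By Lemma 2.1 we may assume that $(\pi,\sigma)$ is basic. By (M3), $m(\rho_s\rtimes\pi',\sigma)\neq0$. Hence $m(I_\pi,\sigma)\ne0$.

Since $\pi\subset\rho^*_{-s}\rtimes\pi'$, Lemma 3.3 gives $m(\pi,\rho^\circ_{s-1/2}\rtimes\sigma')\ne0$. All exponents of $\sigma'$ are at most $s$. So (L2) shows that $\rho^\circ_{s-1/2}\rtimes\sigma'$ is a quotient of $I_\sigma$. Now apply Lemma 3.4. ∎

## 4. The exponent one half

In this section $I_\pi=\tau_{1/2}\rtimes\pi_0$, where $\tau=\rho^1\times\dots\times\rho^r$. We also write $\tau$ for the parameter $\sum\rho^i$.

**Lemma 4.1.** *Suppose that $\tau$ is conjugate-self-dual of sign opposite to that of the parameter of $\pi$. Then $\pi$ is unitary.*

*Suppose also that $\rho+\rho^*\subset\tau$. Let $\pi''$ be obtained by deleting $\rho_{1/2}$ and $\rho^*_{1/2}$, and put $Z=\rho^*_{1/2}\rtimes\pi''$. Then $\pi$ is a full submodule of $\rho^*_{-1/2}\rtimes Z$.*

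*Proof.* We induct on $r$. Suppose first that $\tau$ contains no $\rho+\rho^*$. Then each $\rho^i$ is itself conjugate-self-dual of the opposite sign. By (L2) and (L3), the Hermitian representations $\tau_x\rtimes\pi_0$ are irreducible for $0\le x<\frac12$. They are therefore unitary, and so is the Langlands quotient at the endpoint.

Otherwise $\pi''$ is unitary by induction. Hence
$$\Pi=u(\rho^*)\rtimes\pi''\subset\rho^*_{-1/2}\rtimes Z$$
is semisimple. It is full, by induction in stages, because evaluation maps $u(\rho^*)$ onto $\rho^*_{-1/2}\boxtimes\rho^*_{1/2}$.

Let $\pi'$ be the Langlands quotient of $Z$. Some irreducible summand $A$ of $\Pi$ has nonzero image in $\rho^*_{-1/2}\rtimes\pi'$. By (L1), $A\cong\pi$, so $\pi$ is unitary. The evaluation of $A$ maps onto $\rho^*_{-1/2}\boxtimes\pi'$. Since $Z$ has a unique maximal proper submodule, $A$ is full. ∎

**Lemma 4.2.** *Suppose that the $\rho^i$ are pairwise distinct, and let $\rho=\rho^1$ have dimension $k$. Let $Q$ be a quotient of $r_k(\pi)$ all of whose composition factors have $GL_k$-component $\rho^*_{-1/2}$. Then the central $\mathbb R_{>0}$ acts on $Q$ by a character.*

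*Proof.* We first show that the part of $r_k(I_\pi)$ of exponent $-\frac12$ has class
$$\sum_{S}\Big(\prod_{i\in S}\rho^{i*}\Big)_{-1/2}\boxtimes\Big(\prod_{i\notin S}\rho^i_{1/2}\rtimes\pi_0\Big) \tag{3}$$
in the Grothendieck group. Here $S$ runs over the sets of indices of total dimension $k$.

By (L1), this exponent is minimal. By Hecht–Schmid [HS, §§2–3], higher $\mathfrak u$-homology does not contribute at a minimal exponent. Moreover, the normalized character of this part of $r_k(I_\pi)$ is the term of order $|a|_E^{-k/2}$ in the normalized character of $I_\pi$ at $(a\gamma_1,\gamma_0)$, as $a\to0$.

The induced character formula is a sum over the ways of distributing the eigenvalues among the inducing factors. Normalized tempered characters are bounded. So a term has order $|a|_E^{-k/2}$ only if all $k$ eigenvalues of size $a^{-1}$ go to the general linear factors. If a $GL_2(\mathbb R)$ factor receives just one of them, its discrete series character contributes an extra positive power of $a$. Thus these eigenvalues fill a set $S$ of factors exactly. The corresponding terms sum to the character of (3).

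Let $\pi'$ be obtained by deleting $\rho_{1/2}$. Unitary induction for $GL_k$ is irreducible, so only $S=\{1\}$ contributes $GL_k$-component $\rho^*_{-1/2}$. It contributes $\rho^*_{-1/2}\boxtimes I_{\pi'}$. In particular $\rho^*_{-1/2}\boxtimes\pi'$ occurs at most once in $Q$.

Let $\rho^*_{-1/2}\boxtimes\pi_1$ be any irreducible quotient of $Q$. Then $e(\pi_1)\le\frac12$ by (3), and $\pi\subset\rho^*_{-1/2}\rtimes\pi_1$ by Frobenius reciprocity. So $\pi_1=\pi'$ by (L1).

Let $N$ be the nilpotent part of the generator of $\mathbb R_{>0}$ on $Q$. If $N\neq0$, both $Q/NQ$ and $NQ$ are nonzero quotients of $Q$. Each then contains $\rho^*_{-1/2}\boxtimes\pi'$, so it occurs twice in $Q$. This is a contradiction. ∎

**Proposition 4.3.** *Suppose that the $\rho^i$ are pairwise distinct, that $\rho=\rho^1$ satisfies $\rho\cong\rho^*$, and that $\pi'$ is obtained by deleting $\rho_{1/2}$. Let $I_\sigma=\tau'_{1/2}\rtimes\sigma_0$ with $\tau'$ tempered, possibly empty. Suppose that $\beta=\rho^\circ$ occurs in the parameter of $\sigma_0$. If $m(\pi',\sigma)=1$, then $m(\pi,\sigma)=1$.*

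*Proof.* By Lemma 2.1 we may assume that $(\beta\rtimes\sigma,\pi)$ is basic. Then $(\sigma,\pi')$ is basic too. Realize all $\Sigma_t=\beta_t\rtimes\sigma$ on one space, using the compact picture. Since $\pi\subset\beta^\dagger\rtimes\pi'$, Lemma 3.3 gives a nonzero period $b$ of $(\Sigma_0,\pi)$.

*Step 1: there are intertwining operators $R(t):\Sigma_t\to\Sigma_{-t}$, holomorphic near $0$, with $R(0)=1$.*

The standard intertwining operator on $\beta_t\rtimes I_\sigma$ factors as
$$\beta_t\times\tau'_{1/2}\rtimes\sigma_0\to\tau'_{1/2}\times\beta_t\rtimes\sigma_0\to\tau'_{1/2}\times\beta_{-t}\rtimes\sigma_0\to\beta_{-t}\times\tau'_{1/2}\rtimes\sigma_0 .$$
By (L2) and (L3), each rank-one factor is induced from an operator between families that are irreducible at $t=0$. Multiply each by a power of $t$ so that it is holomorphic and nonzero at $0$. By Schur's lemma, the middle arrow is then a nonzero scalar at $0$, and the outer two are inverse there up to a nonzero scalar.

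Standard intertwining operators are functorial in the inducing representation. So the product descends from $I_\sigma$ to $\sigma$. A constant multiple of it is $R(t)$.

*Step 2: the first-order deformation splits.*

Let $\tilde\beta=\beta\otimes\mathbb C[t]/(t^2)$, with $g$ acting by $\beta(g)(1+t\log|\det g|)$. Put $\tilde\Sigma=\tilde\beta\rtimes\sigma$, so that $t\tilde\Sigma\cong\Sigma_0$. Differentiating $R(t)\Sigma_t(g)=\Sigma_{-t}(g)R(t)$ at $0$ gives
$$2\dot\Sigma_0(g)=\Sigma_0(g)\dot R(0)-\dot R(0)\Sigma_0(g).$$
Hence $v\mapsto v-\frac t2\dot R(0)v$ is an equivariant section of $\tilde\Sigma\to\Sigma_0$. So $t\tilde\Sigma$ is a direct summand. Therefore $b$ extends from $t\tilde\Sigma$ to a period $\tilde b$ of $(\tilde\Sigma,\pi)$, and $\tilde b\circ t\neq0$.

*Step 3: this period cannot come from the boundary.*

Suppose that $m(\pi,\sigma)=0$. Apply Lemma 3.1 with $s=0$. It turns $\tilde b$ into an invariant pairing $B$ between $\tilde\beta\mu^{-1}|\det|^{1/2}\boxtimes\sigma^\flat$ and $r_k(\pi)$, with $B\circ t\ne0$.

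Let $Q$ be the quotient of $r_k(\pi)$ by the kernel of $B$. As a $GL_k$-module, $Q$ embeds in a product of copies of a self-extension of $\beta^\dagger=\rho^*_{-1/2}$. So all its composition factors have that $GL_k$-component.

By invariance of $B$, the nilpotent part of the generator of $\mathbb R_{>0}$ on $Q$ is adjoint to a nonzero multiple of $t$. It is therefore nonzero. This contradicts Lemma 4.2. ∎

## 5. Proof of Theorem A

Let $\phi_\pi$ be the L-parameter of $\pi$, and let brackets denote multiplicity. Consider the following condition.

**(R)** All exponents of $\pi$ and $\sigma$ lie in $\frac12\mathbb Z$, and for all $\rho$ and all $s>0$,
$$[\phi_\pi:\rho_s]\le[\phi_\sigma:\rho^\circ_{s-1/2}],\qquad[\phi_\sigma:\rho_s]\le[\phi_\pi:\rho^\circ_{s-1/2}].$$

Relevance implies (R). Indeed, if $\rho\boxtimes S_d$ contributes $\rho_s$ with $s>0$, then its partner $\rho^\circ\boxtimes S_{d\pm1}$ contributes $\rho^\circ_{s-1/2}$.

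By (M2), $m(\pi,\sigma)\le m(\pi_0,\sigma_0)$. So the equality in Theorem A follows from this claim.

**Claim.** *If (R) holds and $m(\pi_0,\sigma_0)=1$, then $m(\pi,\sigma)=1$.*

We induct on the total number of exponents of $\pi$ and $\sigma$. If there are none, there is nothing to prove. By symmetry assume $s=e(\pi)\ge e(\sigma)$.

Padding preserves the hypotheses and the number of exponents, so we may assume that $(\pi,\sigma)$ is basic. Deleting factors of exponent $s$ from $\pi$ also preserves the hypotheses, because $\sigma$ has no exponent $s+\frac12$.

**Case 1: $s\ge1$.** Choose $\rho_s\subset\phi_\pi$. By (R), $\rho^\circ_{s-1/2}\subset\phi_\sigma$. Define $\pi',\sigma'$ as in Proposition 3.5. Both $(\pi',\sigma)$ and $(\pi',\sigma')$ satisfy (R) and have the original tempered parts. Induction and Proposition 3.5 give the claim.

From now on $s=\frac12$. Write $I_\pi=\tau_{1/2}\rtimes\pi_0$, $I_\sigma=\tau'_{1/2}\rtimes\sigma_0$, and $\Phi=\phi_{\sigma_0}^\circ$. Then $\tau\subset\Phi$ by (R). In every Gan–Gross–Prasad setting, $\Phi$ is conjugate-self-dual of sign opposite to that of $\phi_\pi$.

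Suppose that no $\rho\subset\tau$ satisfies $\tau+\rho^*\subset\Phi$. Then for each $\rho\subset\tau$,
$$[\tau:\rho^*]=[\Phi:\rho^*]=[\Phi:\rho]>0.$$
So $\tau$ is a $*$-stable sum of full isotypic components of $\Phi$, and is conjugate-self-dual of the same sign as $\Phi$. One of the following therefore holds.

- **(a)** Some $\rho\subset\tau$ satisfies $\tau+\rho^*\subset\Phi$.
- **(b)** Lemma 4.1 applies, and $\rho+\rho^*\subset\tau$ for some $\rho$.
- **(c)** $\tau$ is a sum of distinct $\rho^i$ with $\rho^i\cong\rho^{i*}$. In this case put $\rho=\rho^1$.

Let $\pi'$ be obtained by deleting $\rho_{1/2}$. By induction, $m(\pi',\sigma)=1$.

**Case 2: (c) holds.** Proposition 4.3 gives the claim.

**Case 3: (a) or (b) holds.** By (M3), $m(I_\pi,\sigma)\neq0$. By Lemma 3.4, it remains to show that $m(\pi,I_\sigma)\ne0$.

Here $\rho+\rho^*\subset\Phi$. So by (L3), $\sigma_0$ is a summand of some $\rho^\circ\rtimes\sigma_0''$. Corollary 3.2, with exponent $0$, gives $m(\pi_0,\sigma''_0)=1$. Let $\sigma''$ be the Langlands quotient of $\tau'_{1/2}\rtimes\sigma_0''$.

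We find a representation $Z$ such that $m(Z,\sigma'')\ne0$ and $\pi$ is a full submodule of $\rho^*_{-1/2}\rtimes Z$.

- In (a), the pair $(\pi',\sigma'')$ satisfies (R). By induction we may take $Z=\pi'$.
- In (b), take $\pi''$ and $Z=\rho^*_{1/2}\rtimes\pi''$ from Lemma 4.1. The pair $(\pi'',\sigma'')$ satisfies (R), so it has a period by induction. Then $m(Z,\sigma'')\neq0$ by (M3).

Lemma 3.3 now gives $m(\pi,\rho^\circ\rtimes\sigma'')\ne0$. By (L2), $\rho^\circ\rtimes\sigma''$ is a quotient of
$$\bigoplus_{\sigma_1}\tau'_{1/2}\rtimes\sigma_1,$$
where $\sigma_1$ runs over the summands of $\rho^\circ\rtimes\sigma_0''$.

If $\sigma_1\ne\sigma_0$, then $m(\pi_0,\sigma_1)=0$ by uniqueness in (M1). By (M2), that term has no period with $\pi$. So the period is nonzero on the term $\sigma_1=\sigma_0$, which is $I_\sigma$. The claim is proved.

Finally, $\pi\mapsto\pi_0$ identifies the L-packet and component group of $\phi_\psi$ with those of its tempered part. The root-number characters are unchanged by adding summands $\rho_s+\rho^*_{-s}$ [GGP1, §§5–6]. Hence (I) follows from (M1). ∎

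## 6. Cohomological representations of $U(p,q)$

Let $p+q=n+1$ and $H=U(p-1,q)$. Put $h(\pi,\sigma)=m(\pi,\sigma^\vee)$. In codimension one this is $\dim\operatorname{Hom}_H(\pi,\sigma)$. We write $h(X,Y)$ with the two arguments in either order. Passing to $\sigma^\vee$ removes the twist $\circ$ from Proposition 3.5.

### 6.1 Diagrams

Let $X$ have a generalized infinitesimal character, and let $[X:a]$ be the multiplicity of the entry $a$ in it. Define $T^\pm_aX$ by tensoring with the standard representation or its dual, then projecting to the infinitesimal character in which one entry $a$ becomes $a\pm1$. This is zero if $a$ is absent. The functors $T^+_a$ and $T^-_{a+1}$ are biadjoint.

We use the following standard facts [VZ, §6; V, Chapters 7–8].

**(D1)** Irreducible representations with the infinitesimal character $\Lambda$ of a finite-dimensional representation correspond to diagrams on $\Lambda$: arcs joining disjoint pairs of points, and signs with sum $p-q$ on the other points. The arc $\{x<y\}$ is the Langlands datum
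$$\chi_{xy}=z^y\bar z^{-x},$$
of exponent $(y-x)/2$. The signed points form the Harish-Chandra parameter of the discrete series $X_0$. Cohomological representations have the diagrams of §1.3.

**(D2)** Let $X$ be cohomological and $a,a+1\in\Lambda$. Call these points *linked* if they lie in the interval $[x,y]$ of one arc, or carry the same sign. Then $T^+_aX=0$ if and only if they are linked. The same holds for $T^-_{a+1}X$. This is the $\tau$-invariant of $A_{\mathfrak q}(\lambda)$.

**(D3)** Let $\{x,y\}$ be the outer arc of a block of a cohomological $X$, and let $X'$ be obtained by deleting it. Every composition factor of $\chi_{xy}\rtimes X'$ has the same diagram as $X$ outside $[x,y]$.

To see (D3), note that good-range cohomological induction concatenates diagrams, both for standard and for irreducible modules. In the Grothendieck group, $\chi_{xy}\rtimes(\cdot)$ adds an arc to each standard module. Expanding in standard modules shows that $\chi_{xy}\rtimes X'$ is obtained by performing the parabolic induction in the factor belonging to $[x,y]$ and then inducing cohomologically.

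For discrete series, the root-number rule of (M1) is the interlacing rule (B1) [He, X1]. So (B1) says that $h(\pi_0,\sigma_0)=1$. By (M2), it is necessary for a period between *any* two representations in (D1).

Under (B1), neighbouring signed points have equal signs if they come from different diagrams, and opposite signs otherwise.

### 6.2 A reciprocity law for translation functors

The use of translation functors in branching problems is due to Kobayashi and Speh [KS2]. We need an exact identity.

**Lemma 6.1.** *Let $X,Y$ be representations of $U(p,q)$ and $H$, in either order, with generalized infinitesimal characters. Then*
$$h(T_a^\pm X,Y)-h(X,T^\mp_{a\pm1/2}Y)=\big([X:a]-[Y:a\pm\tfrac12]\big)\,h(X,Y).$$

*Proof.* It suffices to treat the upper sign with $X=\pi$ on the larger group and $Y=\sigma$. The other cases follow by applying the automorphism $g\mapsto\bar g$ and rearranging.

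Consider the space
$$\operatorname{Hom}_H(\pi\otimes\mathbb C^{n+1},\sigma)=\operatorname{Hom}_H(\pi,\sigma\otimes(\mathbb C^n)^*)\oplus\operatorname{Hom}_H(\pi,\sigma),$$
which is finite-dimensional by (M1). The operator $C=\frac n2+\sum_{i,j}E_{ij}\otimes e_{ji}$ on $\pi\otimes\mathbb C^{n+1}$ has generalized $a$-eigenspace $T_a^+\pi$. By precomposition it acts on the displayed space as a $2\times2$ block matrix.

By $H$-equivariance, the block $C_{11}$ is computed by the analogous operator on $\sigma\otimes(\mathbb C^n)^*$. Its generalized eigenvalue on $\operatorname{Hom}_H(\pi,T_b^-\sigma)$ is $b-\frac12$. The Schur complement formula gives
$$\det\big((u-C)^{-1}\big)_{22}=\frac{\det(u-C_{11})}{\det(u-C)}. \tag{4}$$

The block on the left is precomposition with a series in $u^{-1}$ whose coefficients lie in $U(\mathfrak{gl}_{n+1})^{GL_n}$. That algebra is generated by the centres of the two enveloping algebras [Kn]. So the block has a single generalized eigenvalue. Its coefficients are universal polynomials in the infinitesimal characters $(\lambda_i)$ of $\pi$ and $(\nu_j)$ of $\sigma$.

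To compute them, take finite-dimensional representations with widely spaced interlacing parameters. All multiplicities in (4) are then one, so the eigenvalue is
$$q(u)=\prod_j(u-\nu_j+\tfrac12)\Big/\prod_i(u-\lambda_i).$$
By Zariski density this holds in general. The left side of (4) is thus $q(u)^{h(\pi,\sigma)}$. Comparing orders at $u=a$ proves the lemma. ∎

**Lemma 6.2.** *Let $X,Y$ be cohomological, in any odd codimension, with $h(X,Y)\ne0$. If $\{x,y\}$ is an arc of $X$, then $x+\frac12,\dots,y-\frac12$ are points of $Y$, and each is linked to the next.*

*Proof.* Pad to codimension one. This does not affect the real entries of the infinitesimal characters, or the vanishing of $T_a^\pm$ for real $a$.

For $a=x,\dots,y-1$ we have $T_a^+X=0$. Lemma 6.1 gives
$$h(X,T^-_{a+1/2}Y)=\big([Y:a+\tfrac12]-1\big)h(X,Y).$$
Hence $a+\frac12$ occurs in $Y$, and $Y_1=T^-_{a+1/2}Y$ satisfies $h(X,Y_1)=0$.

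If $a>x$, then also $T_a^-X=0$. Lemma 6.1 for $(X,Y_1)$ then gives $h(X,T^+_{a-1/2}Y_1)=0$. If $Y_1\neq0$, adjunction makes $Y$ both a submodule and a quotient of $T^+_{a-1/2}Y_1$. That would force $h(X,Y)=0$. So $Y_1=0$, and the points $a\pm\frac12$ are linked. ∎

### 6.3 Proof of Theorem B

*Necessity.* We have already obtained (B1). Let $\{x,y\}$ be an arc of one of the two representations, say $X$, and let $Y$ be the other.

Delete from both diagrams all other arcs of length at least $y-x$, longest first. The diagrams remain cohomological, and $h$ remains nonzero by Corollary 3.2. By Lemma 6.2, the points $x+\frac12,\dots,y-\frac12$ remain in $Y$ and are successively linked.

So either they all carry the same sign, or they all lie in the interval of one remaining arc. That arc has length at most $y-x-1$, so it is $\{x+\frac12,y-\frac12\}$. This is (B2).

*Sufficiency.* We allow any odd codimension and induct on the number of arcs. If there are none, this is the discrete series case.

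Otherwise let $\{x,y\}$ be a longest arc, say of $X$, and let $X'$ be obtained by deleting it. The pair $(X',Y)$ satisfies (B1) and (B2), so $h(X',Y)=1$.

Suppose first that $Y$ has the arc $\{x+\frac12,y-\frac12\}$. By maximality it is the outer arc of its block. Deleting it gives a cohomological $Y'$, and $(X',Y')$ satisfies (B1) and (B2). Induction and Proposition 3.5 give $h(X,Y)=1$.

Otherwise the points $x+\frac12,\dots,y-\frac12$ of $Y$ all carry one sign $\epsilon$. By (M3) and Lemma 2.1, some composition factor $X_1$ of $\chi_{xy}\rtimes X'$ has $h(X_1,Y)\ne0$. By (D3), it agrees with $X$ outside $[x,y]$.

Both $(X_1,Y)$ and $(X,Y)$ satisfy (B1). This forces the points $x+1,\dots,y-1$ to carry the sign $\epsilon$ in both $X_1$ and $X$. So in $X_1$, the points $x$ and $y$ are either joined or both signed. If they were signed, (B1) would give both the sign $\epsilon$, and the signs of $X_1$ would have the wrong sum. Hence they are joined, and $X_1=X$. ∎

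### 6.4 Proof of Corollary C

A cohomological Arthur parameter is a partition of $\Lambda$ into blocks. Its packet is obtained by choosing all possible signatures on the blocks [AJ, AMR]. Relevance means that every block of length $d\ge2$ is matched with a concentric block of length $d\pm1$.

Suppose that $h(X,Y)\ne0$. Let $[x,y]$ be a block of $X$ with outer arc $\{x,y\}$. By (B2), there are two possibilities for $J=[x+\frac12,y-\frac12]$.

- $J$ lies in a block $[x',y']$ of $Y$ that has arcs. If this block is larger than $J$, then $[x'+\frac12,y'-\frac12]$ contains one of the unsigned points $x,y$. Applying (B2) to $\{x',y'\}$ then forces $[x',y']=[x-\frac12,y+\frac12]$.
- $J$ consists of equally signed points lying under no arc. We then declare $J$ to be a block of definite signature.

Do this on both sides, and make all remaining points singleton blocks. The resulting parameters are relevant, and their packets contain $X$ and $Y$. This proves (II).

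Now fix a relevant pair. Every member of its packet satisfies (B2). Indeed, for an arc $\{x,y\}$, the interval $[x+\frac12,y-\frac12]$ is central in the partner block. So it either lies in the core or has its ends joined. The distinguished members are therefore exactly those satisfying (B1).

Consider matched blocks of lengths $d$ and $d-1$. Their cores are concentric and have lengths of opposite parity. If these lengths differ by three or more, two neighbouring signed points of one diagram have equal signs, contrary to (B1). So the lengths are $j$ and $j-1$ for some $1\le j\le d$.

Conversely, choose such a $j$ for each matched pair. Then (B1) determines all signs, and they are constant on each core. The total number of signed points is odd, so the two sums of signs differ by one. The signatures are therefore $(p,q)$ and $(p-1,q)$. Thus each matched pair contributes exactly $d$ independent choices. ∎

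## References

[AJ] J. Adams, J. Johnson, *Endoscopic groups and packets of non-tempered representations*, Compositio Math. 64 (1987).

[AMR] N. Arancibia, C. Mœglin, D. Renard, *Paquets d'Arthur des groupes classiques et unitaires*, Ann. Fac. Sci. Toulouse 27 (2018).

[BP] R. Beuzart-Plessis, *A local trace formula for the Gan–Gross–Prasad conjecture for unitary groups: the archimedean case*, Astérisque 418 (2020).

[C] C. Chen, *Multiplicity formula for induced representations: Bessel and Fourier–Jacobi models over Archimedean local fields*, arXiv:2308.02912.

[CCW] R. Chen, J. Q. Chong, C. Wang, *Non-tempered Gan–Gross–Prasad conjecture for classical groups: the Bessel case*, arXiv:2611.20494.

[CCZ] C. Chen, R. Chen, J. Zou, *Fourier–Jacobi models for real symplectic-metaplectic groups: the basic case*, arXiv:2601.09062.

[CL] C. Chen, Z. Luo, *The local Gross–Prasad conjecture over ℝ: epsilon dichotomy*, arXiv:2204.01212.

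[CS] Y. Chen, B. Sun, *Schwartz homologies of representations of almost linear Nash groups*, J. Funct. Anal. 280 (2021).

[GGP1] W. T. Gan, B. Gross, D. Prasad, *Symplectic local root numbers, central critical L-values, and restriction problems in the representation theory of classical groups*, Astérisque 346 (2012).

[GGP2] W. T. Gan, B. Gross, D. Prasad, *Branching laws for classical groups: the non-tempered case*, Compositio Math. 156 (2020).

[He] H. He, *On the Gan–Gross–Prasad conjecture for U(p,q)*, Invent. Math. 209 (2017).

[HS] H. Hecht, W. Schmid, *Characters, asymptotics and 𝔫-homology of Harish-Chandra modules*, Acta Math. 151 (1983).

[JSZ] D. Jiang, B. Sun, C.-B. Zhu, *Uniqueness of Bessel models: the Archimedean case*, Geom. Funct. Anal. 20 (2010).

[K] A. Knapp, *Representation Theory of Semisimple Groups*, Princeton, 1986.

[Kn] F. Knop, *A Harish-Chandra homomorphism for reductive group actions*, Ann. of Math. 140 (1994).

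[KS1] T. Kobayashi, B. Speh, *Symmetry breaking for representations of rank one orthogonal groups II*, arXiv:1801.00158.

[KS2] T. Kobayashi, B. Speh, *How does the restriction of representations change under translations?*, arXiv:2502.08479.

[LS] Y. Liu, B. Sun, *Uniqueness of Fourier–Jacobi models: the Archimedean case*, arXiv:1209.3075.

[Lu] Z. Luo, *A local trace formula for the local Gan–Gross–Prasad conjecture for special orthogonal groups*, preprint (2020).

[MW] C. Mœglin, J.-L. Waldspurger, *La conjecture locale de Gross–Prasad pour les groupes spéciaux orthogonaux: le cas général*, Astérisque 347 (2012).

[Sa] S. Salamanca-Riba, *On the unitary dual of real reductive Lie groups and the $A_{\mathfrak q}(\lambda)$ modules: the strongly regular case*, Duke Math. J. 96 (1999).

[SV] B. Speh, D. Vogan, *Reducibility of generalized principal series representations*, Acta Math. 145 (1980).

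[SZ] B. Sun, C.-B. Zhu, *Multiplicity one theorems: the Archimedean case*, Ann. of Math. 175 (2012).

[V] D. Vogan, *Representations of Real Reductive Lie Groups*, Birkhäuser, 1981.

[VZ] D. Vogan, G. Zuckerman, *Unitary representations with nonzero cohomology*, Compositio Math. 53 (1984).

[X1] H. Xue, *Bessel models for real unitary groups: the tempered case*, Duke Math. J. 172 (2023).

[X2] H. Xue, *Fourier–Jacobi models for real unitary groups*, J. Funct. Anal. 287 (2024).
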